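\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\del}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\sig}{\sigma}
\renewcommand{\rho}{\varrho}
\renewcommand{\d}{\partial}
\newcommand{\CI}{{\rm CI}}
\newcommand{\AR}{{\rm AR}}
\newcommand{\RD}{{\rm RD}}
\newcommand{\CS}{{\rm CS}}
\newcommand{\TD}{{\rm TD}}
\newcommand{\QD}{{\rm QD}}
\newcommand{\ZD}{{\rm ZD}}
\newcommand{\B}[2]{B_{#1}(#2)}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\on}{\mathbin{\llcorner}}
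\newcommand{\cs}{\text{\rm c}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\rdim}{\operatorname{rdim}}
\newcommand{\sub}{\subset}
\newcommand{\sm}{\setminus}

\begin{document}

\title[The dimension of asymptotic cones]{Higher rank hyperbolicity and
the dimension of asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kleiner's conjecture that the geometric dimension of an arbitrary
$\CAT(\kappa)$ space equals its topological dimension. It follows that the
asymptotic rank of a $\CAT(0)$ space is the maximal dimension of its
asymptotic cones. Under cone inequalities alone we obtain a cohomological
form of this characterization and a higher rank analog of the finiteness
theorem of Rips.
\end{abstract}

\maketitle


\section{Introduction}

A geodesic metric space is Gromov hyperbolic precisely when all of its
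asymptotic cones are $\R$-trees. Accordingly, the dimension of the
asymptotic cones is among the notions of rank that Gromov proposed for
spaces of non-positive curvature (see Sect.~6.B$_2$ in~\cite{Gro}).
Building on~\cite{Wen-AR, KleL}, Goldhirsch and Lang~\cite{GolL} showed
that six other features of hyperbolicity have mutually equivalent analogs
in rank $n$. In this paper we add the dimension of the asymptotic cones to
their list. The main step is the solution of a problem in the dimension
theory of spaces with an upper curvature bound.

To describe the problem, consider a $\CAT(\kappa)$ space $Y$.
Kleiner~\cite{Kle} defined its {\em geometric dimension\/} by induction over
spaces of directions, and proved that it equals the supremum of the
topological dimensions of the {\em compact\/} subsets of $Y$. He conjectured
that it equals the topological dimension of $Y$ itself and confirmed
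this for separable spaces (see also Chapter~14 in~\cite{AleKP}).
However, asymptotic cones and Tits boundaries are typically not separable,
and the dimension of a complete metric space may exceed that of all of its
separable subspaces~\cite{Roy}. For this reason, results on the dimension
of asymptotic cones are usually stated for compact or locally compact
subsets~\cite{Kle, BehM}, except in cases such as Euclidean buildings, where
explicit coverings are available~\cite{LanS}. We prove the conjecture
in general.

The argument uses only a weak form of convexity. A {\em bicombing\/} on a
metric space $Y$ selects for every pair of points a constant speed geodesic
$\sig_{xy} \colon [0,1] \to Y$ from $x$ to $y$. It is
{\em conical\/}~\cite{DesL} if
\[
  d(\sig_{xy}(t),\sig_{x'y'}(t)) \le (1-t)\,d(x,x') + t\,d(y,y')
\]
for all $x,x',y,y'$ and $t$. Examples of spaces with a conical bicombing are
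$\CAT(0)$ spaces, Busemann spaces, and injective metric spaces. We write
$\dim$ for the topological (covering) dimension. Our main result is the
following.

\begin{theorem} \label{thm:main}
Let $Y$ be a metric space that has a conical bicombing or is locally
$\CAT(\kappa)$. For every $n \ge 0$, the following are equivalent:
\begin{enumerate}
\item[$(\RD_n)$] {\em (rectifiable dimension)}
  for $k > n$, no compact subset of\/ $\R^k$ with positive Lebesgue measure
  admits a bi-Lipschitz embedding into $Y$;
\item[$(\CS_n)$] {\em (compact subsets)}
  $\dim K \le n$ for every compact set $K \sub Y$;
\item[$(\TD_n)$] {\em (topological dimension)} $\dim Y \le n$.
\end{enumerate}
In particular, the geometric dimension of every complete, locally
$\CAT(\kappa)$ space equals its topological dimension.
\end{theorem}

The {\em asymptotic rank\/} of a metric space $X$~\cite{Wen-AR} is the
supremum of the dimensions of the finite-dimensional normed spaces whose
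unit ball embeds isometrically into some asymptotic cone of $X$.
Theorem~\ref{thm:main} identifies it with the invariant proposed by Gromov.

\begin{theorem} \label{thm:cones}
If $X$ is quasi-isometric to a space with a conical bicombing, then the
asymptotic rank of $X$ is the supremum of the topological dimensions of its
asymptotic cones. If $X$ is a proper, cocompact $\CAT(0)$ space whose
largest flats have dimension $n$, then every asymptotic cone of $X$ has
topological dimension $n$, and the Tits boundary has topological dimension
$n-1$.
\end{theorem}

For instance, every asymptotic cone of the mapping class group of a surface
of genus $g$ with $p$ punctures has topological dimension $3g-3+p$, provided
this number is positive; see Sect.~\ref{sect:dim}.

The proof of $(\RD_n) \Rightarrow (\TD_n)$ does not construct coverings.
Suppose for simplicity that $Y$ has a conical bicombing.
One has to show that every map from an open set $V \sub Y$ to the sphere
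$S^n$ is null-homotopic. As $H_k(V) = 0$ for $k \ge n$, the only obstruction
lies in $\operatorname{Ext}(H_{n-1}(V),\Z)$, and such a class can be
non-zero although it vanishes on every compact set. We show that
$H_{n-1}(V)$ is a {\em free\/} abelian group. Every $(n-1)$-cycle in $V$
bounds a unique integral current in $Y$, and the supremal density of this
current on $Y \sm V$ turns out to be a discrete norm on the reduced
homology group. By a theorem of Stepr\=ans~\cite{Ste}, abelian groups of
arbitrary cardinality with such a norm are free. The monotonicity estimate
behind the norm comes from radial contractions, as for the support sets of
top-dimensional cycles in~\cite{BesKS}.

Next we turn to the more general setting of~\cite{GolL}. A proper metric
space $X$ satisfies the {\em cone inequalities\/} $(\CI_n)$ if, for some
constant $c$, points at distance $r$ are connected by a curve of length at
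most $cr$, and each integral cycle $Z$ of dimension $1,\dots,n$ supported in
a ball of radius $r$ has a compactly supported filling of mass at most
$cr\,\M(Z)$. Here we obtain the corresponding result for the cohomological
dimension.

\begin{theorem} \label{thm:ci}
Let $X$ be a proper metric space satisfying $(\CI_n)$, $n \ge 1$.
The following are equivalent:
\begin{enumerate}
\item[$(\AR_n)$] $X$ has asymptotic rank at most $n$;
\item[$(\QD_n)$] every asymptotic cone of $X$ has cohomological dimension at
  most $n$ over\/ $\Q$;
\item[$(\ZD_n)$] every compact subset of an asymptotic cone of $X$ has
  cohomological dimension at most $n$ over\/ $\Z$.
\end{enumerate}
If these hold, then every group acting geometrically on $X$ is of type
${\rm FP}_\infty$.
\end{theorem}

For $n = 1$, the last assertion is the homological form of the theorem of
Rips for hyperbolic groups. Note that nothing is assumed about cycles of
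dimension greater than $n$.

Another classical characterization of hyperbolicity is the linear
isoperimetric inequality. In higher rank, it is shown in~\cite{GolL} for
cycles with controlled density. Peteranderl~\cite{Pet}, improving
on~\cite{LanSU}, proved it for all cycles in $\CAT(0)$ spaces of finite
asymptotic Nagata dimension, and Stadler~\cite{Sta} constructed locally
compact $\CAT(0)$ spaces where it fails. We complement
Theorem~\ref{thm:ci} by showing that under $(\CI_n)$ it fails even for
spaces of bounded geometry, and arbitrarily far above the rank. The example
is neither $\CAT(0)$ nor cocompact.

\begin{theorem} \label{thm:example}
For every $k \ge 2$ there exist a proper geodesic space $X$ of bounded
geometry and asymptotic rank $2$ satisfying $(\CI_n)$ for all $n$, a constant
$b > 0$, and integral $k$-cycles in $X$ with masses $v_j \to \infty$ all of
whose fillings have mass at least $b\,v_j \log v_j$.
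\end{theorem}

Sect.~\ref{sect:prelim} lists the results that we use. The discrete norm is
constructed in Sect.~\ref{sect:norm}, and Theorems~\ref{thm:main}
and~\ref{thm:cones} are deduced in Sect.~\ref{sect:dim}.
In Sect.~\ref{sect:simpl} we transfer minimizing simplices to asymptotic
cones, which leads to the proof of Theorem~\ref{thm:ci} in
Sect.~\ref{sect:coh}. The example is described in Sect.~\ref{sect:ex}.

We do not know whether $(\CI_n)$ and $(\AR_n)$ alone bound the topological
dimension of the asymptotic cones. The argument of Sect.~\ref{sect:norm}
does not apply in that generality.


\section{Preliminaries} \label{sect:prelim}

Throughout, $\B{p}{r}$ is the closed ball, and $H_*$ denotes singular
homology with integer coefficients unless specified otherwise.

\subsection*{Dimension}
A metric space $Y$ has $\dim Y \le n$ if and only if every continuous map
from a closed subset of $Y$ to $S^n$ extends continuously to $Y$.
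The dimension does not increase under passage to subspaces, and
$\dim Y \le n$ as soon as every point has a neighborhood of dimension at
most $n$. (See Chapters~3 and~4 in~\cite{Eng}.)
We say that $Y$ has {\em cohomological dimension at most $n$ over $G$\/} if
the Alexander--Spanier (or \v{C}ech) groups $\check H^k(Y,A;G)$ vanish for
all $k > n$ and all closed sets $A \sub Y$.

The {\em rectifiable dimension\/} $\rdim Y$ is the supremum of all $k$ such
that some compact subset of $\R^k$ with positive measure has a bi-Lipschitz
embedding into $Y$. Thus $(\RD_n)$ says that $\rdim Y \le n$.

\subsection*{Discrete norms}
We will use the following result from~\cite{Ste}.

\begin{theorem}[Stepr\=ans] \label{thm:steprans}
Let $G$ be an abelian group. Suppose that there are a function
$\nu \colon G \to [0,\infty)$ and a constant $\theta > 0$ such that
\[
  \nu(a+b) \le \nu(a) + \nu(b), \quad \nu(ma) = |m|\,\nu(a)
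\]
for all $a,b \in G$ and $m \in \Z$, and $\nu(a) \ge \theta$ whenever
$a \ne 0$. Then $G$ is free.
\end{theorem}

\subsection*{Currents}
For a metric space $Y$, let $\bI_{k,\cs}(Y)$ be the union, over all compact
sets $K \sub Y$, of the groups of integral $k$-currents in $K$ in the sense
of Ambrosio and Kirchheim~\cite{AmbK}. Neither completeness nor separability
of $Y$ is needed for this. We write $\|T\|$, $\M(T)$ and $\spt(T)$ for the
mass measure, the total mass, and the support. By a $0$-cycle we mean an
element of $\bI_{0,\cs}(Y)$ whose coefficients sum to zero.
Besides slicing, we need the following facts.
\begin{enumerate}
\item[(C1)] $\bI_{k,\cs}(Y) = 0$ for all $k > \rdim Y$
  (Theorem~4.5 in~\cite{AmbK}).
\item[(C2)] For every $n \ge 1$ there is a $\theta_n > 0$ such that every
  $T \in \bI_{n,\cs}(Y)$ satisfies
  \[
    \Theta_p(T) := \limsup_{r \to 0} \frac{\|T\|(\B{p}{r})}{r^n}
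    \ge \theta_n
  \]
  at $\|T\|$-almost every point $p$. This follows from the comparison of
  $\|T\|$ with Hausdorff measure (Lemma~9.2 and Theorem~9.5
  in~\cite{AmbK}) and the density theorem for rectifiable sets~\cite{Kir}.
\item[(C3)] If $T \in \bI_{k,\cs}(Y)$ and
  $h \colon [a,b] \times \spt(T) \to Y$ is Lipschitz, $h_t := h(t,\cdot)$,
  then $h_\#([a,b] \times T) \in \bI_{k+1,\cs}(Y)$ has support in the image
  of $h$, and
  \[
    h_{b\#}T - h_{a\#}T
    = \d\,h_\#([a,b] \times T) + h_\#([a,b] \times \d T),
  \]
  where the last term is absent for $k = 0$.
  If every $h_t$ is $L$-Lipschitz and every $h(\cdot,x)$ is $v$-Lipschitz,
  then $h_\#([a,b] \times T)$ has mass at most $(k+1)(b-a)vL^k\,\M(T)$
  (see Sect.~2.3 in~\cite{Wen-EII}).
\item[(C4)] For a finite simplicial complex $P \sub \R^N$, the inclusion of
  the simplicial chains into $\bI_*(P) := \bI_{*,\cs}(P)$ induces an
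  isomorphism in homology, and the elements of $\bI_k(P)$ with a given bound
  on mass and boundary mass form a weakly compact set~\cite{FedF}.
\end{enumerate}

\subsection*{Bicombings}
In order to treat both cases of Theorem~\ref{thm:main} at once, we call a
bicombing $\sig$ on $Y$ {\em $L$-contracting\/} if $\sig_{xy}(t)$ depends
continuously on $(x,y,t)$ and
\[
  d(\sig_{px}(t),\sig_{py}(t)) \le Lt\,d(x,y), \quad
  d(p,\sig_{xy}(t)) \le \max\{d(p,x),d(p,y)\}
\]
for all $p,x,y$ and $t$. A set is {\em convex\/} if it contains $\sig_{xy}$
whenever it contains $x$ and $y$. By the second inequality, open and closed
balls are convex. It follows that $Y$ is an absolute neighborhood
retract~\cite{Dug, Him}, and therefore every open subset of $Y$ has the
homotopy type of a CW complex~\cite{Pal}.

A conical bicombing is $1$-contracting. The geodesic bicombing on an open
ball of radius at most $\pi/4$ in a $\CAT(1)$ space is $(\pi/2)$-contracting.
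Indeed, all distances are less than $\pi/2$, so the inequalities follow by
comparison with the unit sphere, where $\sin(tr)/\sin(r) \le \pi t/2$ for
$0 < r \le \pi/2$. After rescaling, we see that every point in a locally
$\CAT(\kappa)$ space has a neighborhood with a $(\pi/2)$-contracting
bicombing.

\subsection*{Asymptotic cones}
An asymptotic cone of $X$ is the ultralimit of a sequence of pointed spaces
$(X,r_i^{-1}d,p_i)$, where $r_i \to \infty$, with respect to a non-principal
ultrafilter $\omega$. The compact subsets of asymptotic cones are, up to
isometry, the compact Gromov--Hausdorff limits of subsets of $X$ rescaled in
this way. Hence, by Definition~1.1 and Proposition~3.1 in~\cite{Wen-AR},
the asymptotic rank of $X$ is the supremum of $\rdim Y$ over all asymptotic
cones $Y$ of $X$.


\section{A discrete norm} \label{sect:norm}

In this section, $Y$ is a metric space with an $L$-contracting bicombing
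$\sig$. The first lemma is a special case of results
in~\cite{Mit, RieS}. We include the short proof.

\begin{lemma} \label{lem:hom}
For every open set $V \sub Y$, the homology of\/ $\bI_{*,\cs}(V)$ is
isomorphic to $H_*(V)$.
\end{lemma}

\begin{proof}
The complex of singular Lipschitz chains in $V$ maps naturally both to the
singular complex and to $\bI_{*,\cs}(V)$. We claim that the two maps induce
isomorphisms in homology. If $V$ is convex and $p \in V$, then the
contraction $(t,x) \mapsto \sig_{px}(t)$ is Lipschitz on bounded sets, so all
three complexes have the homology of a point.

Each of the three theories has a natural Mayer--Vietoris sequence for two
open sets $U,W$. For singular chains this follows by subdivision. For
currents one has to show that every $T \in \bI_{k,\cs}(U \cup W)$ is the sum
of integral currents with support in $U$ and $W$, respectively. We can
assume that $U \ne Y$. The function $u := d(\cdot,Y \sm U)$ has a positive
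lower bound on the compact set $\spt(T) \sm W$, so
$T = T \on \{u > s\} + T \on \{u \le s\}$ is such a decomposition for almost
every small $s > 0$.

Since intersections of convex sets are convex, the claim follows by
induction for finite unions of convex open sets. Every compact subset of an
open set $V$ lies in a finite union of open balls contained in $V$, and the
general case follows by taking the direct limit.
\end{proof}

Next we show that in the top dimension, the density of a current away from
its boundary is bounded from above and cannot be small.

\begin{lemma} \label{lem:density}
Let $n \ge 1$ and $\rdim Y \le n$, and let $T \in \bI_{n,\cs}(Y)$.
\begin{enumerate}
\item If\/ $\B{p}{r}$ is disjoint from $\spt(\d T)$, then
  $\Theta_p(T) \le L^n r^{-n}\,\|T\|(\B{p}{r})$.
\item If $q \in \spt(T) \sm \spt(\d T)$, then
  $\Theta_q(T) \ge (2L)^{-n}\theta_n$.
\end{enumerate}
\end{lemma}

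\begin{proof}
Put $h(s,x) := \sig_{px}(s)$, and let $t \in (0,1)$. The $(n+1)$-current
$h_\#([t,1] \times T)$ vanishes by~(C1), so~(C3) gives
\[
  T - h_{t\#}T = h_\#([t,1] \times \d T).
\]
Since $d(p,h(s,x)) = s\,d(p,x)$, the support of the right side is disjoint
from $\B{p}{tr}$, and $h_t^{-1}(\B{p}{tr}) = \B{p}{r}$. Therefore
\[
  T \on \B{p}{tr} = (h_{t\#}T) \on \B{p}{tr} = h_{t\#}(T \on \B{p}{r}).
\]
As $h_t$ is $Lt$-Lipschitz, $\|T\|(\B{p}{tr}) \le (Lt)^n\|T\|(\B{p}{r})$.
Dividing by $(tr)^n$ and letting $t \to 0$ we get~(1).

For~(2), let $r > 0$ be so small that $\B{q}{2r}$ is disjoint from
$\spt(\d T)$. Since $\|T\|(\B{q}{r})$ is positive, (C2) yields a point
$p \in \B{q}{r}$ with $\Theta_p(T) \ge \theta_n$. Then
$\|T\|(\B{q}{2r}) \ge \|T\|(\B{p}{r}) \ge L^{-n}\theta_n r^n$ by~(1).
\end{proof}

\begin{theorem}[freeness] \label{thm:free}
Let $n \ge 1$ and $\rdim Y \le n$, and let $V \sub Y$ be a non-empty open
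set. Then $H_k(V) = 0$ for all $k \ge n$, and the reduced homology group
$\tilde H_{n-1}(V)$ is free abelian.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:hom} we can work with integral currents. Every cycle in
$Y$ bounds, so by~(C1) there is no non-zero $k$-cycle for $k \ge n$. This
proves the first assertion. It also shows that every $(n-1)$-cycle $Z$ in $Y$
is the boundary of a unique $T_Z \in \bI_{n,\cs}(Y)$, and that the map
$Z \mapsto T_Z$ is additive.

We can assume that $A := Y \sm V$ is non-empty. For an $(n-1)$-cycle $Z$ with
support in $V$, put
\[
  \nu(Z) := \sup_{p \in A} \Theta_p(T_Z).
\]
The compact set $\spt(Z)$ is at positive distance from $A$, thus
$\nu(Z) < \infty$ by Lemma~\ref{lem:density}(1). If $S \in \bI_{n,\cs}(V)$,
then $T_{Z + \d S} = T_Z + S$ agrees with $T_Z$ in a neighborhood of $A$.
Hence $\nu$ descends to a function on $\tilde H_{n-1}(V)$. Since
$\|T + T'\| \le \|T\| + \|T'\|$ and $\|mT\| = |m|\,\|T\|$, this function is
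subadditive and homogeneous. Finally, if the class of $Z$ is non-zero, then
$\spt(T_Z)$ is not contained in $V$. So there is a point
$q \in \spt(T_Z) \cap A$, and $q \not\in \spt(Z)$.
By Lemma~\ref{lem:density}(2), $\nu(Z) \ge (2L)^{-n}\theta_n$.
The result now follows from Theorem~\ref{thm:steprans}.
\end{proof}


\section{Topological dimension} \label{sect:dim}

We first derive the upper bound for the dimension.

\begin{proposition} \label{prop:upper}
If $Y$ has an $L$-contracting bicombing, then $\dim Y \le \rdim Y$.
\end{proposition}

\begin{proof}
We can assume that $n := \rdim Y$ is finite and that $Y$ has more than one
point, so that $n \ge 1$. Let $f \colon A \to S^n$ be a continuous map on a
non-empty closed set $A \sub Y$. By Tietze's theorem, $f$ extends to an open
set $V \supset A$. For every abelian group $G$ and every $k \ge n$,
Theorem~\ref{thm:free} shows that
\[
  H^k(V;G) \cong \operatorname{Hom}(H_k(V),G) \oplus
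  \operatorname{Ext}(H_{k-1}(V),G) = 0.
\]
Hence $H^k(V;\pi_k(S^n)) = 0$ for all $k \ge 1$. Since $V$ has the homotopy
type of a CW complex, and $\pi_1(S^n)$ acts trivially on all $\pi_k(S^n)$,
obstruction theory provides a homotopy $F \colon V \times [0,1] \to S^n$
from a constant map with value $z$ to $f$. Choose a continuous function
$u \colon Y \to [0,1]$ that equals $1$ on $A$ and vanishes in a neighborhood
of $Y \sm V$. The map given by $F(y,u(y))$ for $y \in V$ and by $z$
elsewhere is a continuous extension of $f|_A$ to $Y$. Thus $\dim Y \le n$.
\end{proof}

The lower bound is a standard degree argument (compare~\cite{Kle}).

\begin{proposition} \label{prop:lower}
Suppose that $Y$ has an $L$-contracting bicombing, $k \ge 1$, and
$f \colon E \to Y$ is a bi-Lipschitz embedding of a compact set
$E \sub \R^k$ with positive measure. Then $Y$ has a compact subset of
dimension at least $k$.
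\end{proposition}

\begin{proof}
Extend $f^{-1}$ to a Lipschitz map $g \colon Y \to \R^k$, and let $\lambda$
be a Lipschitz constant for both $f$ and $g$. Fix $\eps > 0$ with
$(3\lambda^2 + 2)\eps < 1/2$. If $Q$ is a sufficiently small cube centered at
a density point $z$ of $E$, with edge length $s$, then every point of $Q$ is
within distance $\eps s$ from $E$. Triangulate $Q$ with simplices of diameter
at most $\eps s$. For every vertex $v$, pick $v' \in E$ with
$|v - v'| \le \eps s$ and put $F(v) := f(v')$. Extend $F$ to $Q$ by
induction over the skeleta, coning off the image of the boundary of each
simplex to the image of one of its vertices. As balls are convex, we have
$d(F(x),F(v)) \le 3\lambda\eps s$ whenever $x$ lies in a simplex with vertex
$v$, hence
\[
  |g(F(x)) - x| \le (3\lambda^2 + 2)\eps s < s/2 .
\]
Thus $g \circ F|_{\d Q}$ is homotopic to the inclusion in $\R^k \sm \{z\}$
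and does not extend to a continuous map $Q \to \R^k \sm \{z\}$. It follows
that the map $(g - z)/|g - z| \colon F(\d Q) \to S^{k-1}$ has no continuous
extension to $F(Q)$, so $\dim F(Q) \ge k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $Y$ is covered by open sets with a $(\pi/2)$-contracting
bicombing. Since the dimension can be bounded locally,
Proposition~\ref{prop:upper} shows that $(\RD_n) \Rightarrow (\TD_n)$.
Clearly $(\TD_n) \Rightarrow (\CS_n)$. If $f \colon E \to Y$ is a
bi-Lipschitz embedding of a compact set $E \sub \R^k$ with positive measure,
then some compact subset of $E$ with positive measure is mapped into one of
the open sets. So $(\CS_n) \Rightarrow (\RD_n)$ by
Proposition~\ref{prop:lower}. For a complete, locally $\CAT(\kappa)$ space,
$(\CS_n)$ holds if and only if the geometric dimension is at most $n$
(Theorem~A in~\cite{Kle}). This gives the last assertion.
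\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
Quasi-isometries induce bi-Lipschitz homeomorphisms of asymptotic cones, and
conical bicombings pass to ultralimits. Hence, by Theorem~\ref{thm:main},
$\dim Y = \rdim Y$ for every asymptotic cone $Y$ of $X$. This proves the
first part. In the second part, every asymptotic cone is a $\CAT(0)$ space of
geometric dimension $n$ and the Tits boundary is a $\CAT(1)$ space of
geometric dimension $n-1$ by Theorem~C in~\cite{Kle}, so
Theorem~\ref{thm:main} applies again.
\end{proof}

Mapping class groups are quasi-isometric to injective metric
spaces~\cite{HaeHP}, and these have conical bicombings~\cite{Lan}. By
Theorem~\ref{thm:main}, the dimension of an asymptotic cone of such a group
is therefore the maximal dimension of its locally compact subsets. Behrstock
and Minsky~\cite{BehM} showed that the latter equals $3g-3+p$.


\section{Minimizing simplices} \label{sect:simpl}

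In this and the next section, $X$ is a proper metric space satisfying
$(\CI_n)$ and $(\AR_n)$. We use two results from~\cite{GolL}.
First, for $1 \le k \le n+1$, every $(k-1)$-cycle $Z$ has a mass minimizing
filling $V \in \bI_{k,\cs}(X)$, and there is a constant $\del_0 > 0$,
independent of $Z$, such that
\begin{equation} \label{eq:lower}
  \|V\|(\B{x}{r}) \ge \del_0 r^k
\end{equation}
whenever $x \in \spt(V)$ and $\B{x}{r}$ is disjoint from $\spt(Z)$
(Theorems~2.2 and~2.3 in~\cite{GolL}). Second, for every $\eps > 0$ there is
an $M_0$ such that in the case $k = n+1$,
\begin{equation} \label{eq:sii}
  \M(V) \le \eps \max\{M_0,\M(Z)\}^{(n+1)/n}.
\end{equation}
This is Wenger's sub-Euclidean isoperimetric inequality (\cite{Wen-AR} and
Theorem~1.1 in~\cite{GolL}).

For a set $F$, let $C_*(F)$ be the chain complex freely generated by all
tuples $s = (y_0,\dots,y_k)$ in $F$, with the usual boundary operator. If $F$
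lies in a metric space and $\rho$ is a positive function on $F$, possibly a
constant, then $C^\rho_*(F)$ denotes the subcomplex generated by the tuples
with
\[
  \diam s \le \min_j \rho(y_j).
\]
For $F' \sub F$ we put $C^\rho_*(F,F') := C^\rho_*(F)/C^\rho_*(F')$.
If $F$ is finite, then $P_\rho(F) \sub \R^F$ is the simplicial complex
spanned by the same tuples. By~(C4), the chain map
\[
  J \colon C^\rho_*(F) \to \bI_*(P_\rho(F))
\]
that sends each tuple to the corresponding affine simplex induces an
isomorphism in homology.

The following construction is standard (compare Proposition~6.2
in~\cite{GolL}).

\begin{lemma} \label{lem:simplices}
There exist a constant $A \ge 1$, a function $N$, and a chain map
$\iota \colon C_k(X) \to \bI_{k,\cs}(X)$, defined for $k \le n+1$, such that
$\iota(x) = \bb{x}$ for all $x \in X$ and the following holds for every
tuple $s = (x_0,\dots,x_k)$ and every $r > 0$ with $\diam s \le r$:
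\begin{enumerate}
\item $\M(\iota s) \le Ar^k$ and $\spt(\iota s) \sub \B{x_0}{Ar}$;
\item for all $\eps > 0$, $\spt(\iota s)$ can be covered by $N(\eps)$ balls
  of radius $\eps r$;
\item if $k = n+1$, then $\M(\iota s) = o(r^{n+1})$ as $r \to \infty$,
  uniformly in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inductively, let $\iota s$ be a minimizing filling of $Z := \iota\d s$.
If (1) holds in degree $k-1$, then the cone inequality gives the mass bound
in degree $k$, with a larger constant. By~\eqref{eq:lower}, $\spt(\iota s)$
is within distance $(\M(\iota s)/\del_0)^{1/k}$ from $\spt(Z)$, and (1)
follows. Again by~\eqref{eq:lower}, a set of points in $\spt(\iota s)$ at
distance $> \eps r$ from $\spt(Z)$ and $> 2\eps r$ from each other has at
most $A/(\del_0\eps^k)$ elements. This yields~(2) by induction.
Finally, (3) follows from~(1) and~\eqref{eq:sii}.
\end{proof}

To pass to an asymptotic cone, we push these simplices into a finite complex
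before taking the limit.

\begin{proposition} \label{prop:alpha}
Let $Y$ be an asymptotic cone of $X$, let $F \sub Y$ be a finite set, and let
$\del > 0$. Then there exist a finite set $E$ with $F \sub E \sub Y$ and an
augmentation preserving chain map
$\alpha \colon C_*(F) \to \bI_*(P_{4\del}(E))$ such that
\begin{enumerate}
\item $\alpha$ vanishes in all degrees $k > n$;
\item for every tuple $s = (y_0,\dots,y_k)$, the support of $\alpha s$ lies in
  the simplex spanned by $E \cap \B{y_0}{A \diam s + 2\del}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be the $\omega$-limit of $(X,d_i,p_i)$, where $d_i = r_i^{-1}d$.
Represent every $y \in F$ by a sequence $(y^i)$ in $X$. For a tuple $s$ in
$F$, write $s^i$ for the corresponding tuple in $X$. Let $K_i$ be the union
of the sets $\spt(\iota s^i)$ over all tuples with at most $n+2$ entries.
By Lemma~\ref{lem:simplices}, $K_i$ lies in a $d_i$-ball of bounded radius
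about $p_i$, and there is a number $m$ independent of $i$ such that $K_i$ is
covered by the $d_i$-balls of radius $\del$ about some points
$e_1^i,\dots,e_m^i \in K_i$. Let $e_l \in Y$ be the point represented by
$(e_l^i)$, and put $E := F \cup \{e_1,\dots,e_m\}$. Identifying $E$ with the
standard basis of $\R^E$, define $\phi_i \colon K_i \to \R^E$ by
\[
  \phi_i(x) := \frac{\sum_l \psi_l^i(x)\,e_l}{\sum_l \psi_l^i(x)}, \quad
  \psi_l^i(x) := \max\{0,2\del - d_i(x,e_l^i)\}.
\]
The denominator is at least $\del$, so the maps $\phi_i$ are uniformly
Lipschitz with respect to $d_i$. Only finitely many distances are involved,
thus for $\omega$-almost all $i$ we have $\phi_i(K_i) \sub P_{4\del}(E)$, and
each current
\[
  \alpha_i s := \phi_{i\#}(\iota s^i)
\]
has support in the simplex specified in~(2). The masses of these currents
and of their boundaries are bounded. By~(C4), we can define $\alpha s$ as the
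weak $\omega$-limit of $\alpha_i s$. This is a chain map in degrees
$k \le n+1$. For $k = n+1$, Lemma~\ref{lem:simplices}(3) shows that
$\M(\alpha_i s) \to 0$, hence $\alpha s = 0$. We can therefore extend
$\alpha$ by zero to all higher degrees.
\end{proof}


\section{Cohomological dimension and finiteness properties}
\label{sect:coh}

We draw two conclusions from Proposition~\ref{prop:alpha}. The first uses
that $\alpha$ vanishes above degree $n$.

\begin{lemma} \label{lem:vanish}
There is an $\eps \in (0,1)$ with the following property. Let $Y$ be an
asymptotic cone of $X$, let $K' \sub K \sub Y$, and let
$\rho \colon Y \to (0,\infty)$ be $1$-Lipschitz. Then, for every abelian group
$G$ and every $k > n$, the map
\[
  H_k(C^{\eps\rho}_*(K,K') \otimes G) \to H_k(C^\rho_*(K,K') \otimes G)
\]
induced by the inclusion is zero.
\end{lemma}

\begin{proof}
Put $a := A+1 \ge 2$ and $\eps := 1/(15a)$. As every cycle involves only
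finitely many points, it suffices to treat a pair of finite sets $F' \sub F$
in place of $K' \sub K$. Apply Proposition~\ref{prop:alpha} with
$2\del = \eps \min_F \rho$. For $y \in F$, put
$E_y := E \cap \B{y}{a\eps\rho(y)}$. Choose a map $\pi \colon E \to F$ such
that $e \in E_{\pi(e)}$ whenever $e \in \bigcup_{y \in F}E_y$, and
$\pi(e) \in F'$ whenever $e \in \bigcup_{y \in F'}E_y$. Extend $\pi$ to a
linear map $\R^E \to \R^F$.

For a generator $s = (y_0,\dots,y_l)$ of $C^{\eps\rho}_*(F)$, let
$\Delta(s) \sub \R^F$ be the simplex spanned by all $y_j$ and all
$\pi(E_{y_j})$. If $y' \in \pi(E_{y_j})$, then
\[
  d(y_j,y') \le a\eps(\rho(y_j) + \rho(y'))
  \le a\eps(2\rho(y_j) + d(y_j,y')),
\]
thus $d(y_j,y') \le 3a\eps\rho(y_j) \le 4a\eps\rho(y_0)$. It follows that all
vertices of $\Delta(s)$ are within distance $5a\eps\rho(y_0) = \rho(y_0)/3$
from $y_0$. Hence $\Delta(s)$ is a simplex of $P := P_\rho(F)$, and if $s$ is
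a tuple in $F'$, then it is a simplex of $P' := P_\rho(F')$.

Both $Js$ and $\pi_\#\alpha s$ lie in the acyclic complex
$\bI_*(\Delta(s))$, and $\Delta(s') \sub \Delta(s)$ for every face $s'$ of
$s$. By the acyclic carrier theorem, the two chain maps
\[
  J,\ \pi_\#\alpha \colon C^{\eps\rho}_*(F,F') \to \bI_*(P)/\bI_*(P')
\]
are chain homotopic. The second vanishes in degree $k$, so the first induces
zero on $H_k(\,\cdot \otimes G)$. On the other hand,
$J \colon C^\rho_*(F,F') \to \bI_*(P)/\bI_*(P')$ is a homology isomorphism
between complexes of torsion-free groups, and so it remains one after
tensoring with $G$. This gives the result.
\end{proof}

The second conclusion uses that $\alpha$ is defined on all tuples, regardless
of their size. Cycles in degree $0$ are again understood to be reduced.

\begin{lemma} \label{lem:acyclic}
Put $B := 2A+5$. For every asymptotic cone $Y$ of $X$ and every $k \ge 0$,
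every cycle in $C^1_k(Y)$ bounds in $C^B_*(Y)$.
\end{lemma}

\begin{proof}
Let $z$ be such a cycle, and write $z = \d w$, where $w \in C_{k+1}(F)$ for a
finite set $F \sub Y$. Apply Proposition~\ref{prop:alpha} with $\del = 1$.
For a generator $s$ of $C^1_*(F)$, the points of $E$ within distance $A+2$
from an entry of $s$ span a simplex of $P_B(E)$ that carries both $Js$ and
$\alpha s$. Hence $J$ and $\alpha$ are chain homotopic on $C^1_*(F)$, and
$Jz$ is homologous to $\alpha z = \d\alpha w$ in $\bI_*(P_B(E))$.
Thus $z$ bounds in $C^B_*(E)$.
\end{proof}

We transfer this back to $X$ by a subdivision argument of the kind used by
Riley~\cite{Ril} for groups with highly connected asymptotic cones.

\begin{proposition}[coarse acyclicity] \label{prop:coarse}
For all $k \ge 0$ and $r > 0$ there is an $r' \ge r$ such that every cycle in
$C^r_k(X)$ bounds in $C^{r'}_*(X)$.
\end{proposition}

\begin{proof}
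Call a subset of $X$ an {\em $(m,R)$-set\/} if it has at most $m$ points and
diameter at most $mR$. We claim that for all $j$ and $m$ there is an $m'$
such that, for $R \ge m'$, every $(m,R)$-set $F$ lies in an $(m',R)$-set $E$
with the property that all cycles in $C^R_j(F)$ bound in $C^{2BR}_*(E)$.

Suppose not. Then for every $i$ there are $R_i \ge i$ and an $(m,R_i)$-set
$F_i$ for which this fails with $m' = i$. Let $Y$ be an asymptotic cone with
scaling factors $R_i$ and base points in $F_i$. Enumerate the sets $F_i$. For
$\omega$-almost all $i$, the enumerations identify the complexes
$C^{R_i}_*(F_i)$ with a fixed complex, which maps to $C^1_*(Y)$ and has a
finitely generated group of $j$-cycles. By Lemma~\ref{lem:acyclic}, the
images of all these cycles bound in $C^B_*(E)$ for some finite set $E \sub Y$
containing the limit of the sets $F_i$. Represent each $e \in E$ by a
sequence $(e^i)$, and put $E_i := F_i \cup \{e^i : e \in E\}$. For
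$\omega$-almost all $i$, the map $e \mapsto e^i$ takes $C^B_*(E)$ into
$C^{2BR_i}_*(E_i)$, and the composition $F_i \to E \to E_i$ moves points by
at most $R_i$. The induced map $C^{R_i}_*(F_i) \to C^{2BR_i}_*(E_i)$ is then
chain homotopic to the inclusion. Since $E_i$ is an $(m',R_i)$-set for some
$m'$ independent of $i$, this is a contradiction, and the claim holds.

Now put $\del := \frac12(2B)^{-(k+1)}$. For every sufficiently large $R$ we
construct a chain map
\[
  \beta \colon C^R_j(X) \to C^{(2B)^j\del R}_j(X) \sub C^{R/2}_j(X),
  \quad j \le k+1,
\]
such that for every tuple $s$ of degree $j$, the points occurring in $s$ or
$\beta s$ form an $(m_j,\del R)$-set, with $m_j$ independent of $s$ and $R$.
If $\diam s \le \del R$, put $\beta s := s$. Otherwise, by induction on $j$,
let $\beta s$ be the filling of the cycle $\beta\d s$ provided by the claim
at the scale $(2B)^{j-1}\del R$.

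Choose $r' \ge r/\del$ such that $\beta$ exists for all $R \ge r'$.
A cycle $z \in C^r_k(X)$ bounds a chain $w \in C^R_{k+1}(X)$ for some $R$. If
$R > r'$, then $z = \beta z = \d\beta w$, so we can replace $R$ by $R/2$.
After finitely many steps, $R \le r'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Suppose that $(\AR_n)$ holds. Let $Y$ be an asymptotic cone, let
$K' \sub K \sub Y$ be closed sets, and let $k > n$. For every open covering
of $Y$ there is a positive $1$-Lipschitz function $\rho$ such that each
generator of $C^\rho_*(Y)$ lies in a member of the covering. Conversely, for
any such function, all tuples in a ball $\B{y}{\rho(y)/3}$ belong to
$C^\rho_*(Y)$. Hence, by Sect.~6.5 in~\cite{Spa},
\[
  \check H^k(K,K';G) = \varinjlim_\rho
  H^k(\operatorname{Hom}(C^\rho_*(K,K'),G)).
\]
Over $\Q$, cohomology is dual to homology, so $(\QD_n)$ follows from
Lemma~\ref{lem:vanish}.

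If $K$ is compact, it suffices to consider constant functions $\rho$. Let
$u$ be an integral $k$-cocycle on $C^\rho_*(K,K')$, and put
$\del := \eps\rho/3$. Choose a map of pairs $\pi \colon (K,K') \to (F,F')$
that moves points by at most $\del$, where $F \sub K$ is finite and
$F' = F \cap K'$. By Lemma~\ref{lem:vanish}, $u$ vanishes on all $k$-cycles
of $C^{3\del}_*(F,F') \otimes \R/\Z$. As $C^{3\del}_*(F,F')$ is free and
finitely generated in each degree, the restriction of $u$ to this complex is
a coboundary. The map $C^\del_*(K,K') \to C^{3\del}_*(K,K')$ induced by $\pi$
factors through $C^{3\del}_*(F,F')$ and is chain homotopic to the inclusion.
Thus $u$ restricts to a coboundary on $C^\del_*(K,K')$. This proves $(\ZD_n)$.

Let $\Gam$ be a group acting geometrically on $X$. Then $\Gam$ is finitely
generated and quasi-isometric to $X$, so Proposition~\ref{prop:coarse} holds
for $\Gam$ with a word metric. The complexes $C^r_*(\Gam)$ exhaust the
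standard resolution of $\Z$, and they are free and finitely generated over
$\Z\Gam$ in each degree. By Brown's criterion (Theorem~2.2 in~\cite{Bro}),
$\Gam$ is of type ${\rm FP}_\infty$.

Finally, if $(\AR_n)$ fails, then some asymptotic cone $Y$ contains a closed
$(n+1)$-ball $K$. Since $\check H^{n+1}(K,\d K;G) \cong G$, $(\ZD_n)$ fails.
By the exact sequence of the triple $(Y,K,\d K)$, one of the groups
$\check H^{n+1}(Y,\d K;\Q)$ and $\check H^{n+2}(Y,K;\Q)$ is non-zero, so
$(\QD_n)$ fails as well.
\end{proof}


\section{An example with bounded geometry} \label{sect:ex}

A metric space has {\em bounded geometry\/} if for all $r > s > 0$, the
number of $s$-balls needed to cover an $r$-ball is uniformly bounded.
The example is the mapping telescope of a tower of congruence coverings,
closed off with a cone.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $M_0 = \Gam \backslash \HH^k$ be a closed oriented arithmetic hyperbolic
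manifold~\cite{Bor}, with $\Gam$ isomorphic to a subgroup of
${\rm GL}_m(\Z)$ for some $m$. For $j \ge 0$, let $\Gam_j$ be the normal
subgroup of elements congruent to the identity modulo $2^j$, and put
$M_j := \Gam_j \backslash \HH^k$. Then $[\Gam_j : \Gam_{j+1}] \le 2^{m^2}$.
A non-trivial element of $\Gam_j$ has an entry of absolute value at least
$2^j - 1$, hence word length at least a fixed positive multiple of $j$.
Since $\Gam_j$ is normal and $M_0$ is compact, there is an $\eps > 0$ such
that every non-trivial element of $\Gam_j$ moves every point of $\HH^k$ by at
least $\eps(j+1)$.

Let $T$ be the rooted tree whose vertices at level $j$ are the cosets of
$\Gam_j$ in $\Gam$, with an edge of length one from $\gam\Gam_{j+1}$ to
$\gam\Gam_j$. Put
\[
  X' := \Gam \backslash (\HH^k \times T),
\]
and let $h \colon X' \to [0,\infty)$ be the level function, so that
$\{h = j\} = M_j$. Let $X$ be the length space obtained by attaching the cone
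$M_0 \times [-1,0]$, with the metric $(1+t)^2g_{M_0} + dt^2$, to $X'$ along
$M_0$. Let $o$ be the apex, and extend $h$ by $h := d(o,\cdot) - 1$.
As $T$ has bounded valence, $X$ is proper and has bounded geometry.

If $\gam \ne 1$ moves a point of $T$ at level $t$ by less than $t$, then it
fixes a vertex at level $\lfloor t/2 \rfloor$ and so belongs to
$\Gam_{\lfloor t/2 \rfloor}$. Thus every $\gam \ne 1$ moves every point of
$\HH^k \times T$ at level $t$ by at least a fixed positive multiple of $t+1$.
It follows that there is an $\eta > 0$ such that for $x \ne o$ and
$r \le \eta\,d(o,x)$, the ball $\B{x}{r}$ is isometric to a ball in
$\HH^k \times T$ if $h(x) \ge 1$. If $h(x) < 1$, it lies in a set that is
uniformly bi-Lipschitz equivalent to a $2r$-ball in the product of a tree and
a rescaled copy of $\HH^k$. These model spaces are $\CAT(0)$, so the cone
inequalities hold for cycles in $\B{x}{r}$ by~(C3). If $r > \eta\,d(o,x)$,
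then $\B{x}{r} \sub \B{o}{(1+\eta^{-1})r}$, and we apply~(C3) to the flow
that moves all points down the tree and the cone with unit speed until they
reach $o$. This flow consists of $1$-Lipschitz maps. Hence $X$ satisfies
$(\CI_n)$ for all $n$.

The same local description shows that every asymptotic cone of $X$ is, away
from at most one point, locally isometric to a product of two non-trivial
$\R$-trees. Such a product is a two-dimensional $\CAT(0)$ space, and so the
asymptotic rank of $X$ equals $2$.

Now let $Z_j$ be the fundamental cycle of the level set $M_j$, with mass
$v_j = [\Gam : \Gam_j]\,v_0$. Then $v_j \to \infty$ and
$v_j \le 2^{m^2 j}v_0$. Let $V \in \bI_{k+1,\cs}(X)$ be any filling of $Z_j$.
For almost every $t \in (0,j)$, the slice $V_t := \d(V \on \{h \le t\})$ is
an integral cycle, and $Z_j - V_t = \d(V \on \{h > t\})$. The projection
$\pi \colon X' \to M_0$ is locally $1$-Lipschitz, and $M_0$ carries no
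non-zero integral $(k+1)$-current. Therefore
\[
  \M(V_t) \ge \M(\pi_\#V_t) = \M(\pi_\#Z_j) = v_j .
\]
By the coarea inequality, $\M(V) \ge j\,v_j \ge b\,v_j\log v_j$ for some
$b > 0$ and all $j \ge 1$.
\end{proof}


\end{document}
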